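\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\YY}{\mathcal{Y}}
\newcommand{\dP}{\mathcal{S}}
\newcommand{\hY}{\widehat{Y}}
\newcommand{\hL}{\widehat{L}}
\newcommand{\hP}{\widehat{P}}
\newcommand{\eu}[2]{\langle #1,#2\rangle}
\newcommand{\sHom}{\underline{\Hom}}
\newcommand{\sExt}{\underline{\Ext}}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\SI}{SI}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
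\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\adj}{adj}

\begin{document}
\title[The Finiteness Conjecture of King, Tollu, and Toumazet]{The Finiteness Conjecture of King, Tollu, and Toumazet for Quivers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
King, Tollu, and Toumazet conjectured that the Littlewood-Richardson coefficients of a given value stretch to only finitely many polynomials, and that the value $3$ stretches to $2n+1$ or $\binom{n+2}{2}$. We prove both statements for semi-invariants of any quiver without oriented cycles. We also list the polynomials for the value $4$ and determine, for every value, the largest possible degree.
\end{abstract}
\maketitle

\section{Introduction}
For partitions $\lambda,\mu,\nu$, the stretched Littlewood-Richardson coefficient $P(n)=c^{n\nu}_{n\lambda,n\mu}$ is a polynomial in $n$ \cite{DW02}. King, Tollu, and Toumazet \cite[Conjecture 3.3]{KTT} predicted that the single number $P(1)$ nearly determines $P$:
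\begin{itemize}
\item (Saturation and Fulton) If $P(1)$ is $0$ or $1$, then $P$ is constant.
\item (Value Two) If $P(1)=2$, then $P(n)=n+1$.
\item (Value Three) If $P(1)=3$, then $P(n)=2n+1$ or $P(n)=\binom{n+2}{2}$.
\item (Finiteness) For each $k$, only finitely many $P$ have $P(1)=k$.
\end{itemize}
The first item is due to Knutson, Tao, and Woodward \cite{KT,KTW}, and the second to Ikenmeyer \cite{Ike}. Prasad \cite{Pra} proved the third for rectangular Kostka numbers. Garber, Pak, and Slonim \cite{GPS} then proved the third and fourth for all Kostka numbers, and record both as open for Littlewood-Richardson coefficients.

The same questions make sense in greater generality. Let $Q$ be a quiver without oriented cycles, let $\alpha,\beta$ be dimension vectors with $\eu{\alpha}{\beta}=0$, and from now on put
\[
P(n)=\dim\SI(Q,\alpha)_{\sigma_{n\beta}}.
\]
We call $P$ a \emph{stretching polynomial}. Here the first item was proven by Derksen and Weyman \cite{DW00,DW11}, using an argument of Belkale \cite{Bel}, and the second by Sherman \cite{She}. The third was proposed by Chindris \cite[Conjecture 1.1]{Pra}. We prove the two remaining items for all quivers.

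\begin{Theorem}\label{Finite}
For each $k$, only finitely many stretching polynomials satisfy $P(1)=k$, as $Q$, $\alpha$, and $\beta$ vary.
\end{Theorem}

\begin{Theorem}\label{Small}
If $P(1)=3$, then $P(n)$ is $2n+1$ or $\binom{n+2}{2}$. If $P(1)=4$, then $P(n)$ is $3n+1$, $(n+1)^2$, or $\binom{n+3}{3}$.
\end{Theorem}

Both rest on a bound for the degree. Kostka numbers satisfy $\deg P\leq P(1)-1$ \cite{GPS}. In general this inequality fails, and the optimal replacement is governed by the del Pezzo surface $\dP$ of degree $5$. For $k\geq1$, let
\[
D(k)=\max\bigl(\{k-1\}\cup\{H^2+1: H\text{ a nef and big divisor on }\dP,\ h^0(\dP,H)=k\}\bigr).
\]

\begin{Theorem}\label{Degree}
The largest degree of a stretching polynomial with $P(1)=k\geq 1$ is $D(k)$. One has $D(k)=k-1$ for $k\leq5$, while $D(6)=6$. For all $k$,
\begin{equation}\label{Closed}
D(k)\leq 2k-\tfrac12\bigl(\sqrt{40k-15}-3\bigr),
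\end{equation}
with equality when $k=1+5m(m+1)/2$ for an integer $m\geq1$.
\end{Theorem}

The case $k=2$ is the main theorem of \cite{She}. Theorem \ref{Finite} is not effective, since it uses a boundedness theorem of Hacon and Xu \cite{HX}, and we do not list the polynomials for $k\geq5$.

Our method is to recover a general representation $V$, to first order, from the divisor $\{W:\Hom(V,W)\neq0\}$. The model is the theta map for vector bundles on curves, studied by Brivio and Verra \cite{BV}. We control the singularities of this divisor by counting morphisms according to their rank, as in \cite{Sch92,CB,Bel,She}. The cohomological input is Teleman's quantization theorem, used as in \cite{BBFPR,BP}. In the last section we return to Littlewood-Richardson coefficients and show that they already attain $D(k)$.

\section{Preliminaries and Notation on Semi-Invariants}\label{Prelim}
We work over $\C$. For representations $V,W$ of $Q$, the map
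\[
d^V_W:\bigoplus_{x\in Q_0}\Hom(V(x),W(x))\to\bigoplus_{a\in Q_1}\Hom(V(ta),W(ha)),\qquad \phi\mapsto W(a)\phi(ta)-\phi(ha)V(a),
\]
has kernel $\Hom(V,W)$ and cokernel $\Ext(V,W)$, of dimensions $\hom(V,W)$ and $\operatorname{ext}(V,W)$. Their difference is the Ringel form
\[
\eu{\alpha}{\beta}=\sum_x\alpha(x)\beta(x)-\sum_a\alpha(ta)\beta(ha)
\]
of the dimension vectors. Inside this form we let a representation stand for its dimension vector. If $S\subseteq V$ and $T$ is a quotient of $W$, then $\Ext(V,W)\to\Ext(S,T)$ is onto. Put $q(\alpha)=\eu{\alpha}{\alpha}$ and $\sigma_\beta=-\eu{\cdot}{\beta}$. The Coxeter transformation $\tau$ is the isometry with $\eu{x}{\tau y}=-\eu{y}{x}$. A dimension vector is \emph{sincere} if no entry is zero, and \emph{primitive} if its entries are coprime.

When $\eu{\alpha}{\beta}=0$, put $c(V,W)=\det d^V_W$ and $\alpha\circ\beta=\dim\SI(Q,\alpha)_{\sigma_\beta}$. We write
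\[
P(n)=\alpha\circ n\beta,\qquad \hP(n)=n\alpha\circ\beta,\qquad k=\alpha\circ\beta .
\]
A representation $V$ with $\eu{V}{\beta}=0$ is \emph{$\beta$-semistable} if $\eu{S}{\beta}\geq0$ for all $S\subseteq V$. A representation $W$ with $\eu{\alpha}{W}=0$ is \emph{$\alpha$-semistable} if $\eu{\alpha}{S}\leq0$ for all $S\subseteq W$. \emph{Stable} means strict inequality for nonzero proper $S$. In either sense the semistable representations form an abelian category whose simple objects are the stable ones. A dimension vector is stable if its general representation is. Reversing all arrows exchanges the roles of $\alpha$ and $\beta$, so every statement below has a mirror image, which we use freely.

We need the following known facts.

\smallskip
\noindent\textbf{(A)} \cite{DW00} The functions $c(\cdot,W)$ span $\SI(Q,\alpha)_{\sigma_\beta}$. The functions $c(V,\cdot)$ span the semi-invariants of weight $\eu{\alpha}{\cdot}$ on $\Rep(Q,\beta)$, and this space also has dimension $\alpha\circ\beta$. If $\beta$ is sincere, the weight of any nonzero semi-invariant on $\Rep(Q,\beta)$ is $\eu{\alpha}{\cdot}$ for a unique dimension vector $\alpha$. Up to scalars, $c(V,\cdot)$ is multiplicative in exact sequences of $\beta$-semistable representations. Finally, $V$ is $\beta$-semistable if and only if $c(V,W)\neq0$ for some $W$ of dimension $n\beta$, $n\geq1$.

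\smallskip
\noindent\textbf{(B)} \cite{DW00,DW11} If $k\leq1$, then $P(n)=k$ for all $n\geq1$. We assume $k\geq1$ throughout.

\smallskip
\noindent\textbf{(C)} \cite[Section 3]{DW11} Let the stable factors of a general $V\in\Rep(Q,\alpha)$ have the distinct dimension vectors $\alpha_i$, with multiplicities $c_i$. This is the \emph{stable decomposition} of $\alpha$. One can order it so that $\eu{\alpha_i}{\alpha_j}=0$ for $i<j$. One has $c_i=1$ if $q(\alpha_i)<0$, and
\begin{equation}\label{Product}
\alpha\circ n\beta=\prod_i\binom{\alpha_i\circ n\beta+c_i-1}{c_i}.
\end{equation}
For $j\geq2$, the vector $j\alpha$ is stable if and only if $\alpha$ is stable and $q(\alpha)<0$.

\smallskip
\noindent\textbf{(D)} \cite{Sch92} Let $Z_\gamma$ be the variety of pairs $W_1\subseteq W$ with $W\in\Rep(Q,\beta)$ and $\dim W_1=\gamma$. It is smooth and irreducible of dimension $\dim\Rep(Q,\beta)+\eu{\gamma}{\beta-\gamma}$. Its image $R_\gamma\subseteq\Rep(Q,\beta)$ is closed. The differential of $Z_\gamma\to\Rep(Q,\beta)$ has kernel $\Hom(W_1,W/W_1)$ and cokernel $\Ext(W_1,W/W_1)$. So if the kernel vanishes at one point, $R_\gamma$ has codimension $-\eu{\gamma}{\beta-\gamma}$. Also, by generic smoothness, a general $W$ has $\Ext(S,W/S)=0$ for all $S\subseteq W$. If a general $W$ has only scalar endomorphisms, then it is stable for the weight $\eu{\beta+\tau^{-1}\beta}{\cdot}$.

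\smallskip
\noindent\textbf{(E)} \cite{Sch91}, \cite[Section 2]{DW11} Let $E$ be \emph{exceptional}, that is, $\Hom(E,E)=\C$ and $\Ext(E,E)=0$. The category $E^\perp$ of all $M$ with $\Hom(E,M)=\Ext(E,M)=0$ is equivalent to $\Rep(Q')$, where $Q'$ has no oriented cycles and one vertex fewer than $Q$. The inclusion $\Rep(Q')\to\Rep(Q)$ is exact and preserves the Ringel form and the numbers $\alpha\circ\beta$.

\section{Moduli Spaces and Their Cohomology}
Let $Y$ be the good quotient of the $\beta$-semistable locus in $\Rep(Q,\alpha)$. It is a normal projective variety with rational singularities, and it carries an ample line bundle $L$ with $H^0(Y,L^n)=\SI(Q,\alpha)_{\sigma_{n\beta}}$; see \cite{King} and \cite[Proposition 3.1]{She}. Thus $d:=\dim Y=\deg P$, and $d=1-q(\alpha)$ if $\alpha$ is stable.

The section ring of $L$ is the ring of invariants of a reductive group in a polynomial ring. It therefore has rational singularities \cite{Bou}, so it is Cohen-Macaulay with negative $a$-invariant \cite{Wat}. For $d\geq 1$ this gives
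\begin{equation}\label{Vanish}
H^i(Y,L^n)=0\quad\text{if }0<i<d,\text{ or if }i=d\text{ and }n\geq0.
\end{equation}
In particular $P(0)=1$, and Serre duality gives
\begin{equation}\label{Serre}
h^0(Y,\omega_Y\otimes L^n)=(-1)^dP(-n)\qquad(n\geq1).
\end{equation}

The mirror objects are written $(\hY,\hL)$. So $\hY$ is the quotient of the $\alpha$-semistable locus $R^{ss}$ of $R:=\Rep(Q,\beta)$ by $G:=\GL(Q,\beta)$, and its Hilbert polynomial is $\hP$. Let $\WW_x$ be the tautological equivariant bundles on $R$. Where the stabilizer is $\C^*$, the tangent bundle $T$ of the space of orbits fits into an exact sequence
\begin{equation}\label{Tangent}
0\to\OO\to\bigoplus_x\WW_x^*\otimes\WW_x\to\bigoplus_a\WW_{ta}^*\otimes\WW_{ha}\to T\to0.
\end{equation}
Taking determinants, as in \cite{FRS}, the anticanonical bundle has weight $\eu{\beta+\tau^{-1}\beta}{\cdot}$. On $Y$ it has weight $\sigma_{\alpha+\tau\alpha}$.

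For a representation $V$, let $\Phi(V)$ be the two-term complex of equivariant bundles on $R$ whose fiber at $W$ is $d^V_W$.

\begin{Proposition}\label{Faithful}
Let $\beta$ be sincere. Let $R'\subseteq R$ be the semistable locus of some weight, and suppose $R\setminus R'$ has codimension at least $2$. Then $H^i(R',\WW_x^*\otimes\WW_y)^G=0$ for $i>0$, and for all $V_1,V_2$ and $i$,
\[
\Ext^i_{R'}(\Phi(V_1),\Phi(V_2))^G=\Ext^i_Q(V_2,V_1).
\]
\end{Proposition}
\begin{proof}
The unstable locus is stratified by Harder-Narasimhan types $(\beta^1,\dots,\beta^l)$. Each stratum has a one-parameter subgroup acting on the factors with weights $w_1>\dots>w_l$. Put $\eta=-\sum_{i<j}(w_i-w_j)\eu{\beta^i}{\beta^j}$. The quantization theorem \cite{Tel,HL}, written out for quivers in \cite[Section 3]{BBFPR}, says that an equivariant bundle has the same invariant cohomology on $R$ and $R'$ if its weights are less than $\eta$ on each stratum.

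That codimension $2$ suffices here is due to Belmans and Petrella \cite{BP}; we recall why. For $m<l$, put $\gamma_m=\beta^1+\dots+\beta^m$. The set $R_{\gamma_m}$ is unstable, and by (D) it has codimension $-\eu{\gamma_m}{\beta-\gamma_m}$. Hence
\[
\eta=-\sum_{m<l}(w_m-w_{m+1})\eu{\gamma_m}{\beta-\gamma_m}\geq2(w_1-w_l).
\]
The weights of $\WW_x^*\otimes\WW_y$ have absolute value at most $w_1-w_l$, so the theorem applies.

On the affine space $R$ there is no higher cohomology, and $H^0(R,\WW_x^*\otimes\WW_y)^G$ is spanned by the paths from $x$ to $y$ \cite{LP}. These are independent, being nonzero of distinct multidegrees in the arrows. So the contravariant functor sending the indecomposable projective $P_x$ to $\WW_x$ is fully faithful on complexes of projectives up to homotopy. It sends the standard projective resolution of $V$ to $\Phi(V)$.
\end{proof}

\section{Two Inductive Devices}
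Formula (\ref{Product}) reduces questions about $P$ to stable $\alpha$. The next lemma does the same for $\beta$.

\begin{Lemma}\label{BetaDecomp}
Let $\beta=\sum c_j\beta_j$ be the stable decomposition, and put $P_j(n)=\alpha\circ n\beta_j$. Then $\deg P\leq\sum_j\deg P_j$. If $c_1=1$ and $P_j=1$ for all $j\neq1$, then $P=P_1$.
\end{Lemma}
\begin{proof}
Vanishing of $\Ext$ between general representations persists when their dimensions are multiplied by $n$. So by (D), every representation of dimension $n\beta$ has a filtration with $c_j$ factors of dimension $n\beta_j$ for each $j$. By (A), a $\beta$-semistable $V$ is then $\beta_j$-semistable for each $j$. We obtain a morphism $Y\to\prod_jY_j$ to the corresponding moduli spaces. It pulls $\boxtimes_jL_j^{c_j}$ back to the ample bundle $L$, so it is finite.

In the second situation $Y_j$ is a point for $j\neq1$, so there is a semi-invariant $f$ of weight $\sigma_{\beta-\beta_1}$ with no $\beta$-semistable zero. For $g$ of weight $\sigma_{n\beta}$, finiteness shows that $g/f^n$ is integral over $\bigoplus_m\SI(Q,\alpha)_{\sigma_{m\beta_1}}$. Hence $g/f^n$ is a polynomial.
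\end{proof}

The second device removes divisors of nonstable representations.

\begin{Definition}
An $\alpha$-stable vector $\beta$ is \emph{reduced} if it is sincere and no $R_\gamma$ with $\eu{\alpha}{\gamma}\geq0$ and $\gamma$ not proportional to $\beta$ is a divisor.
\end{Definition}

\begin{Lemma}\label{Codim}
If $\beta$ is reduced, then the nonstable locus in $R$ has codimension at least $2$, with one exception. If $\beta=2\beta_0$ and $q(\beta_0)=-1$, it contains the single divisor $R_{\beta_0}$.
\end{Lemma}
\begin{proof}
It remains to consider $R_{j\beta_0}$, where $\beta=m\beta_0$ with $\beta_0$ primitive and $0<j<m$. By (C), general representations of dimensions $j\beta_0$ and $(m-j)\beta_0$ are stable and not isomorphic. By (D), the codimension is $-j(m-j)q(\beta_0)$.
\end{proof}

\begin{Proposition}\label{Reduce}
Let $\beta$ be $\alpha$-stable but not reduced. Then there are a quiver $Q'$ with fewer vertices and dimension vectors $\alpha',\beta'$ with the following properties.
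\begin{itemize}
\item[i.] $\beta'$ is $\alpha'$-stable, $q(\beta')=q(\beta)$, and $n\alpha'\circ\beta'=n\alpha\circ\beta$ for all $n$.
\item[ii.] If $\alpha$ is $\beta$-stable and $q(\alpha)\leq0$, then $\alpha'$ is $\beta'$-stable and $q(\alpha')\leq q(\alpha)$. If equality holds, then $\alpha'\circ n\beta'=\alpha\circ n\beta$ for all $n$.
\end{itemize}
\end{Proposition}
\begin{proof}
We first find an exceptional $\beta$-stable $E$, of dimension $\epsilon$, such that $f=c(E,\cdot)$ is nonzero and has this property:
\begin{itemize}
\item[($*$)] every semi-invariant of weight $\eu{n\alpha}{\cdot}$ on $\{f\neq0\}$ extends to $R$.
\end{itemize}
If $\beta$ is not sincere, choose $x$ outside its support from which no other such vertex can be reached, and take $E=P_x$. Its proper subrepresentations are sums of $P_y$ with $\beta(y)>0$, so it is stable, and $f$ is constant.

Otherwise some $R_\gamma$ as in the definition is a divisor, cut out by an irreducible semi-invariant $f$. Choose a rational weight $\theta$ close to $\eu{\alpha}{\cdot}$ with $\theta(\beta)=0$ and $\theta(\gamma)>0$. Its semistable locus $R'$ lies between the $\alpha$-stable and $\alpha$-semistable loci, and it misses $R_\gamma$. The quotient of $R'$ is projective and maps birationally onto the normal variety $\hY$, which proves ($*$). Invariant functions on $R'$ are constant, so $f$ spans its weight space. By (A), $f=c(E,\cdot)$ with $\epsilon\circ\beta=1$. Since $f$ is irreducible, $E$ is stable. By (B), its moduli space is a point, so $q(\epsilon)=1$ and $E$ is exceptional.

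Let $V\in\Rep(Q,\alpha)$ be general. Divide $V$ by the subrepresentation $\Hom(E,V)\otimes E$, and then form the universal extension with quotient a sum of copies of $E$. The result $V'$ lies in $E^\perp$ and has dimension $\alpha'=\alpha+r\epsilon$, where $r=-\eu{\epsilon}{\alpha}$. A general $W\in R$ also lies in $E^\perp$. Using (E), regard $\alpha'$ and $\beta'=\beta$ as dimension vectors of $Q'$. The weights $\eu{\alpha}{\cdot}$ and $\eu{\alpha'}{\cdot}$ agree on $E^\perp$, so $W$ stays stable.

A semistable $M$ of dimension $n\alpha'+j\epsilon$ has $\hom(E,M)\geq j$, so $f^j$ divides $c(M,\cdot)$. By (A), property ($*$) therefore holds for $\alpha'$ too. Multiplication by $f^{nr}$ identifies the two weight spaces on $\{f\neq0\}$. This proves i.

In ii, $V$ and $E$ are stable and not isomorphic, so there are no morphisms between them. Thus $r\geq0$, $\eu{\alpha}{\epsilon}\leq0$, and we have $0\to V\to V'\to E^r\to0$. Let $S\subseteq V'$ lie in $E^\perp$ and satisfy $\eu{S}{\beta}=0$. Then $S\cap V$ is $0$ or $V$. Accordingly $S$ or $V'/S$ is a sum of copies of $E$ lying in $E^\perp$, hence zero. So $V'$ is stable in $E^\perp$. Also
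\[
q(\alpha')=q(\alpha)+r\eu{\alpha}{\epsilon}\leq q(\alpha).
\]
If equality holds, then $r=0$ or $\Ext(V,E)=0$. By (D), the stable decomposition of $\alpha'$ on $Q$ then consists of $\alpha$ and $r$ copies of $\epsilon$. Now apply (\ref{Product}) and (E).
\end{proof}

\section{Outline of the Proofs}
The previous section lets us assume that $\alpha$ and $\beta$ are stable and that $\beta$ is primitive and reduced. Consider the rational map $V\mapsto[c(V,\cdot)]$ from $Y$ to $\mathbb{P}^{k-1}$. By Proposition \ref{Faithful}, deformations of $V$ are the same as deformations of the cokernel sheaf of $\Phi(V)$, which is supported on $\Theta=\{c(V,\cdot)=0\}$. Section \ref{Sing} shows that this sheaf is very close to a line bundle on $\Theta$. Section \ref{Diff} deduces that its deformations with $\Theta$ fixed come from $H^2(\hY,\hL^{-1})$. This group vanishes unless $\hY$ is a surface, which gives $d\leq k-1$. Surfaces are treated in Section \ref{Surf}, and account for the other term in $D(k)$.

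With the dimension bounded, Theorem \ref{Small} comes down to one case, which we settle by comparing the canonical classes of $Y$ and $\hY$. Theorem \ref{Finite} follows by placing the moduli spaces of each dimension in a bounded family.

\section{Singularities of the Determinantal Divisor}\label{Sing}
Fix a general $V\in\Rep(Q,\alpha)$. By (D),
\begin{equation}\label{General}
\Ext(K,V/K)=0\quad\text{for all }K\subseteq V.
\end{equation}

\begin{Lemma}\label{Torsion}
Let $K\subseteq V$, and let $C$ be any representation. There is an exact sequence $0\to C_1\to C\to C_2\to0$ with
\[
\Hom(C_1,C_2)=0,\qquad\Ext(K,C)=\Ext(K,C_2),\qquad\eu{K}{C}\geq\eu{\alpha}{C_2}.
\]
\end{Lemma}
\begin{proof}
Let $C_1$ be the largest subrepresentation of $C$ that has a filtration by quotients of $V/K$. Then $\Hom(V/K,C_2)=0$, which gives the first claim. By (\ref{General}), $\Ext(K,C_1)=0$, which gives the second. Finally,
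\[
\eu{K}{C}\geq\eu{K}{C_2}=\eu{\alpha}{C_2}-\eu{V/K}{C_2}\geq\eu{\alpha}{C_2}.\qedhere
\]
\end{proof}

Let $\gamma$ be a dimension vector with $m:=\eu{\alpha}{\gamma}\geq0$, and put $N=\dim\Rep(Q,\gamma)$. Let $R^+(\gamma)$ be the open set of those $T\in\Rep(Q,\gamma)$ whose quotients $T'$ all satisfy $\eu{\alpha}{T'}\geq0$. Let $R^{++}(\gamma)$ be the open subset where the inequality is strict for nonzero proper quotients. For $m=0$ these are the semistable and stable loci. Put
\[
\Omega(\gamma)=\{(T,[\phi]):T\in R^+(\gamma),\ [\phi]\in\mathbb{P}\Hom(V,T)\},
\]
with the scheme structure given by the equations $d^V_T\phi=0$.

\begin{Proposition}\label{Cone}
For $j\geq1$, the locus $\hom(V,T)\geq m+j$ has codimension at least $j$ in $R^+(\gamma)$. Over $R^{++}(\gamma)$, the scheme $\Omega(\gamma)$ is normal of pure dimension $N+m-1$, and its singular locus has codimension at least $3$.
\end{Proposition}
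\begin{proof}
Counting equations, each component of $\Omega(\gamma)$ has dimension at least $N+m-1$. Stratify by the rank of $\phi$, and write $K,I,C$ for its kernel, image, and cokernel. By (\ref{General}), the choice of $K$ depends on $\eu{K}{I}$ parameters. The choice of injections $I(x)\to\C^{\gamma(x)}$ and of a compatible $T$ depends on $N+\eu{I}{\gamma}$ more. So the stratum has dimension
\[
\eu{K}{I}+N+\eu{I}{\gamma}-1=N+m-1-\eu{K}{C}.
\]
Lemma \ref{Torsion} gives $\eu{K}{C}\geq0$. Hence $\Omega(\gamma)$ is a local complete intersection of pure dimension $N+m-1$, and the first assertion follows.

The differential of the equations at $(T,[\phi])$ has cokernel $\Ext(K,T)$, which is $\Ext(K,C)$ by (\ref{General}). For $\eu{\alpha}{\gamma'}>0$, put $J(\gamma')=\{T\in R^{++}(\gamma'):\Ext(V,T)\neq0\}$. Let $z$ be a lower bound for the codimensions of all the $J(\gamma')$. By the first assertion we may take $z=1$.

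Consider a singular point over $R^{++}(\gamma)$. Lemma \ref{Torsion} gives a proper quotient $C_2$ of $T$ with $\Ext(K,C_2)\neq0$. Then $\eu{K}{C}\geq\eu{\alpha}{C_2}\geq1$ and $C_2\in J(\dim C_2)$. Moreover $\eu{C_1}{C_2}\leq0$. So by the dimension formula in (D), the representations $C$ having such a quotient form a set of codimension at least $z$. For fixed $\phi$, the compatible $T$ form an affine space that maps affinely onto $\Rep(Q,\dim C)$. Thus the singular points have codimension at least $z$ in their stratum, and at least $1+z$ in $\Omega(\gamma)$. By Serre's criterion, $\Omega(\gamma)$ is normal over $R^{++}(\gamma)$.

It remains to improve $z$ to $2$. If $m>0$, then $\Omega(\gamma)$ is proper over $R^{++}(\gamma)$ with nonempty connected fibers. Being normal there, it is irreducible. The preimage of $J(\gamma)$ thus has dimension at most $N+m-2$, and its fibers have dimension at least $m$. So $\dim J(\gamma)\leq N-2$.
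\end{proof}

Now put $\Theta=\{c(V,\cdot)=0\}\subseteq R^{ss}$ and $\Sigma=\{W\in R^{ss}:\hom(V,W)\geq2\}$. A first-order deformation of $V$ or of $W$ changes $d^V_W$, and so induces a linear map $\Hom(V,W)\to\Ext(V,W)$. Let $\MM_W$ be the space of maps induced by deformations of $W$.

\begin{Proposition}\label{Corank}
Suppose that the nonstable locus in $R$ has codimension at least $2$. Then $\Sigma$ has codimension at least $3$ in $R$. At a general point $W$ of a component of codimension $3$, the following hold.
\begin{itemize}
\item[i.] $\hom(V,W)=2$, and $\MM_W$ is a $3$-dimensional space of $2\times2$ matrices on which the quadratic form $\det$ is nondegenerate.
\item[ii.] Every map induced by a deformation of $V$ lies in $\MM_W$.
\end{itemize}
\end{Proposition}
\begin{proof}
A strictly semistable $W$ lies in some $R_\gamma$ with $\eu{\alpha}{\gamma}=0$. If $W\in\Sigma$ and $(W_1\subseteq W)\in Z_\gamma$, then $\hom(V,W_1)+\hom(V,W/W_1)\geq2$. By Proposition \ref{Cone}, this condition has codimension at least $2$ in the semistable part of $Z_\gamma$. The preimage of $\Sigma$ is a union of fibers of $Z_\gamma\to R_\gamma$. So $\Sigma\cap R_\gamma$ has codimension at least $2$ in $R_\gamma$, and at least $4$ in $R$.

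We may now work over the stable locus, where $\Omega=\Omega(\beta)$ is normal of dimension $N-1$, with $N=\dim R$. The components of $\Omega$ that dominate components of $\Theta$ are birational onto them, since $\Sigma$ has codimension at least $2$. Their union is open and closed and meets every nonempty fiber. The fibers are connected, so this union is all of $\Omega$. Hence the preimage of $\Sigma$ has dimension at most $N-2$. It follows that the locus $\hom(V,W)\geq h$ has codimension at least $h+1$ for $h\geq2$.

Let $W$ be general in a component $\Sigma_0$ of codimension $3$. Then $\hom(V,W)=2$. The singular locus of $\Omega$ has dimension at most $N-4$, so $\Omega$ is smooth along the whole fiber over $W$. This says that $\MM_W\,\phi=\Ext(V,W)$ for every nonzero $\phi\in\Hom(V,W)$. Equivalently, the orthogonal complement of $\MM_W$ for the form $\det$ contains no matrix of rank one. That complement therefore has dimension at most $1$. Directions tangent to $\Sigma_0$ induce the zero map, so $\dim\MM_W\leq3$. This proves i.

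Since $V$ is general, $\Sigma_0$ lies in a component of $\{(V,W):\hom(V,W)\geq2\}$ which, with its reduced structure, is smooth over $\Rep(Q,\alpha)$ at $(V,W)$. So every deformation of $V$ lifts to a tangent vector to that component. Such a vector induces the zero map, which proves ii.
\end{proof}

\section{Recovering $V$ from Its Divisor}\label{Diff}
\begin{Proposition}\label{Torelli}
Suppose that $\beta$ is sincere, that the nonstable locus in $R$ has codimension at least $2$, and that $\dim\hY\neq2$. Then $\operatorname{ext}(V,V)\leq k-1$ for general $V\in\Rep(Q,\alpha)$.
\end{Proposition}
\begin{proof}
Write $\Phi(V)=(\partial:A\to B)$ on $R^{ss}$, and let $F$ be its cokernel. Give $\Theta$ the scheme structure defined by $\det\partial$. A first-order deformation $\xi$ of $V$ changes $\partial$ by a map $\delta_\xi:A\to B$, and changes $\det\partial$ by $\tr(\adj(\partial)\delta_\xi)$. This defines a linear map from $\Ext(V,V)$ to the space of semi-invariants of weight $\eu{\alpha}{\cdot}$ modulo $\det\partial$. The target has dimension $k-1$. Let $\xi$ be in the kernel; we show that $\xi=0$.

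By Proposition \ref{Faithful}, $\xi\mapsto[\delta_\xi]$ identifies $\Ext(V,V)$ with $\Ext^1(F,F)^G$. Both $F$ and $\OO_\Theta$ are Cohen-Macaulay, and $F$ is a line bundle on $\Theta\setminus\Sigma$. Since $\Sigma$ has codimension at least $2$ in $\Theta$, we get $\sHom(F,F)=\OO_\Theta$. So there is an exact sequence
\[
0\to H^1(\Theta,\OO_\Theta)^G\to\Ext^1(F,F)^G\to H^0(R^{ss},\sExt^1(F,F)).
\]
The group $H^1(\Theta,\OO_\Theta)^G$ lies between $H^1(\hY,\OO)$ and $H^2(\hY,\hL^{-1})$ in the long exact sequence of the divisor $\Theta$. Both vanish by (\ref{Vanish}), because $\dim\hY\neq2$. It therefore suffices to show that $[\delta_\xi]$ vanishes locally.

In the exact sequence
\[
0\to\OO_\Theta\to\sHom(B,F)\to\sHom(A,F)\to\sExt^1(F,F)\to0,
\]
the first three terms have depth at least $3$ at any point of codimension at least $4$ in $R$. The last term has positive depth there. So we need only examine points of codimension at most $3$.

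Off $\Sigma$, the sheaf $\sExt^1(F,F)$ is locally $\OO_\Theta$, and $[\delta_\xi]$ is a unit times $\tr(\adj(\partial)\delta_\xi)$. This is zero on $\Theta$.

There remains the generic point of a component of $\Sigma$ of codimension $3$. Let $(O,\mathfrak m)$ be its local ring in $R$. In suitable bases, $\partial$ is the direct sum of an identity matrix and a $2\times2$ matrix $M$. By Proposition \ref{Corank}, the entries of $M$ generate $\mathfrak m$. We have
\[
\Ext^1_O(F,F)=\Mat_2(O)/\bigl(\Mat_2(O)M+M\Mat_2(O)\bigr).
\]
Our class is represented by a matrix $\delta$ with $b(M,\delta)=u\det M$ for some $u\in O$. Here $b(M,\delta)=\tr(\adj(M)\delta)$ is the bilinear form of $\det$. After subtracting $uM/2$ from $\delta$, we have $b(M,\delta)=0$.

Reducing this equation modulo $\mathfrak m^2$ shows that $\delta\bmod\mathfrak m$ is orthogonal to $\MM$. By Proposition \ref{Corank} it also lies in $\MM$, on which $b$ is nondegenerate. Hence $\delta\equiv0\bmod\mathfrak m$. So $\delta$ gives a relation, with coefficients in $\mathfrak m$, among four generators of $\mathfrak m$. Such a relation is a Koszul relation, as one sees by changing the generators to a regular system of parameters and $0$. This means that $\delta=s(M)$ for an endomorphism $s$ of $\Mat_2(O)$ that is skew for $b$. As $\mathfrak{so}_4=\mathfrak{sl}_2\oplus\mathfrak{sl}_2$, we get $\delta=X_1M+MX_2$ for some $X_1,X_2$. The class is zero.
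\end{proof}

\section{The Case of Surfaces}\label{Surf}
\begin{Proposition}\label{Surface}
Let $\beta$ be $\alpha$-stable with $q(\beta)=-1$. There is a nef and big divisor $H$ on $\dP$ with $\hP(n)=\chi(\dP,nH)$. If $\beta$ is reduced, then $H$ can be chosen so that $q(\alpha)=-H^2$.
\end{Proposition}
\begin{proof}
By Proposition \ref{Reduce} we may assume that $\beta$ is reduced. It is primitive, so a general weight near $\eu{\alpha}{\cdot}$ has no strictly semistable points. The moduli space $X$ of this weight is a smooth projective surface mapping birationally onto $\hY$. It is unirational, hence rational. The pullback $H$ of $\hL$ is nef and big, and $\hP(n)=\chi(X,nH)$ since $\hY$ has rational singularities.

By Lemma \ref{Codim}, Proposition \ref{Faithful} applies to $X$. The bundle $\OO$ is a summand of $\WW_x^*\otimes\WW_x$, so (\ref{Tangent}) gives $H^i(X,T_X)=0$ for $i>0$. By Riemann-Roch and Noether's formula,
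\[
0\leq\chi(X,T_X)=2K_X^2-10.
\]
A rational surface with $K_X^2\geq5$ is $\mathbb{P}^2$ or a Hirzebruch surface blown up at most three times, so it deforms to a del Pezzo surface. Since $X$ is rigid, it is itself del Pezzo of degree at least $5$. It is thus a blow-down of $\dP$, and we pull $H$ back to $\dP$.

Finally, let $V_1,V_2$ have dimensions $\alpha_1,\alpha_2$ with $\eu{\alpha_i}{\beta}=0$. After a twist by a character, the complexes $\Phi(V_i)$ descend to $X$. They have rank zero and first Chern class $-H_i$, where $H_i$ is the divisor class of weight $\eu{\alpha_i}{\cdot}$. Proposition \ref{Faithful} and Riemann-Roch give
\begin{equation}\label{Intersection}
\eu{\alpha_2}{\alpha_1}=\chi(\Phi(V_1),\Phi(V_2))=-H_1\cdot H_2.\qedhere
\end{equation}
\end{proof}

We record the numerical consequences. Let $H$ be nef and big on $\dP$. Put $k=h^0(H)$, $s=-K_\dP\cdot H$, and $g=h^0(K_\dP+H)=\chi(-H)$. Riemann-Roch, vanishing, and the Hodge index theorem give
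\[
2k-2=H^2+s,\qquad 2g-2=H^2-s,\qquad s^2\geq5H^2.
\]
Thus $H^2+1=k-1+g$. If $g\geq1$, then $H^2\geq s\geq5$, so $k\geq6$. Hence
\begin{equation}\label{GenusZero}
k\leq5\quad\Longrightarrow\quad g=0\ \text{ and }\ D(k)=k-1.
\end{equation}
Since $s\geq3$, we also have $D(k)\leq2k-3$ for $k\geq2$. Solving $H^2+\sqrt{5H^2}\leq2k-2$ bounds $H^2+1$ by the right side of (\ref{Closed}). That side also exceeds $k-1$, because $k^2-5k+10>0$. Equality holds for $H=-mK_\dP$, where $k=1+5m(m+1)/2$ and $H^2=5m^2$. In particular $D(6)=6$.

\section{Proof of Theorem \ref{Degree}}
We prove that $d\leq D(k)$. Examples attaining the bound are given in Section \ref{LR}. We use induction on $|Q_0|$, and then on the total dimension of $\alpha+\beta$. By (B) we may assume $k\geq2$.

Suppose that $\alpha$ is not stable. Let $k_i$ and $d_i$ be the value at $1$ and the degree of $\alpha_i\circ n\beta$. Discard the indices with $k_i=1$, which have $d_i=0$. By (\ref{Product}),
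\[
k=\prod_ik_i',\qquad d=\sum_id_i',\qquad\text{where } k_i'=\binom{k_i+c_i-1}{c_i},\quad d_i'=c_id_i.
\]
If $c_i=1$, then $d_i'\leq D(k_i')$ by induction. If $c_i\geq2$, then $d_i\leq1$ by (C), so $d_i'\leq k_i'-1$. This settles the case of one index. For several indices, use $D(k_i')\leq2k_i'-3$ and apply repeatedly the inequality
\[
(2x-3)+(2y-3)\leq xy-1\qquad(x,y\geq2).
\]
It gives $d\leq k-1$.

If $\beta$ is not stable, argue in the same way with the mirror of (\ref{Product}) and Lemma \ref{BetaDecomp}. Now $d\leq\sum d_j$, and for $c_j\geq2$ we have $d_j\leq2k_j-3\leq\binom{k_j+1}{2}-1\leq k_j'-1$.

Suppose that $\beta=m\beta_0$ with $m\geq2$. Put $k_0=\alpha\circ\beta_0$, which is at least $2$ by (B). For nonzero spaces of polynomials one has
\begin{equation}\label{Hopf}
\dim(U_1U_2)\geq\dim U_1+\dim U_2-1.
\end{equation}
So $k\geq2k_0-1$, and by induction $d\leq D(k_0)\leq2k_0-3<k$.

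We may thus assume that $\alpha$ and $\beta$ are stable and that $\beta$ is primitive. Then $d=1-q(\alpha)=\operatorname{ext}(V,V)\geq1$ for general $V$. If $\beta$ is not reduced, Proposition \ref{Reduce} gives a smaller quiver with the same $k$ and with degree at least $d$, and induction applies. If $\beta$ is reduced, the nonstable locus has codimension at least $2$ by Lemma \ref{Codim}. When $\dim\hY\neq2$, Proposition \ref{Torelli} gives $d\leq k-1$. When $\dim\hY=2$, Proposition \ref{Surface} gives $d=H^2+1$ with $h^0(H)=k$. \qed

\section{Proof of Theorem \ref{Small}}
Let $k$ be $3$ or $4$. Then $1\leq d\leq k-1$ by Theorem \ref{Degree}, and $d=1$ gives $P(n)=(k-1)n+1$. Theorem \ref{Degree} also shows that the value $2$ stretches to $n+1$.

In (\ref{Product}), the factors different from $1$ can have the following data $(k_i,c_i)$:
\begin{equation}\label{Options}
(k,1);\qquad(2,k-1);\qquad\text{two copies of }(2,1).
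\end{equation}
The last two cases give $\binom{n+k-1}{k-1}$ and $(n+1)^2$. In the first we may replace $\alpha$ by $\alpha_i$. So let $\alpha$ be stable. If $d=2$, the mirror of Proposition \ref{Surface} and (\ref{GenusZero}) give $P(-1)=0$. Together with $P(0)=1$ and $P(1)=k$, this yields $\binom{n+2}{2}$ for $k=3$ and $(n+1)^2$ for $k=4$.

It remains to show that $k=4$ and $d=3$ force $P(n)=\binom{n+3}{3}$. Take a counterexample with the fewest vertices, and then with the least total dimension. As above, $\alpha$ is stable. It is primitive since $q(\alpha)=-2$.

The stable decomposition of $\beta$ also has one of the shapes (\ref{Options}). By Lemma \ref{BetaDecomp}, the last two give $d\leq2$, and the first leaves $P$ unchanged when $\beta$ is replaced by $\beta_j$. So $\beta$ is stable. It is primitive, since otherwise $k_0\geq4$ and $k\geq7$ by (\ref{Hopf}). The mirror of Proposition \ref{Reduce}.i shows that $\alpha$ is reduced. Proposition \ref{Reduce}.ii shows that $\beta$ is reduced, since Theorem \ref{Degree} forbids $q(\alpha')<-2$. So both vectors are sincere, both nonstable loci have codimension at least $2$, and $1\leq\dim\hY\leq3$.

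A polynomial of degree at most $3$ with values $0,0,1,4$ at $-2,-1,0,1$ is $\binom{n+3}{3}$. So by (\ref{Serre}), $\omega_Y\otimes L$ or $\omega_Y\otimes L^2$ has a nonzero section, and in either case the latter does. This section extends from the stable locus to a semi-invariant on $\Rep(Q,\alpha)$. By (\ref{Tangent}) and (A), there is a representation $M$, possibly zero, with
\[
\dim M=2\beta-\alpha-\tau\alpha,\qquad c(\cdot,M)\neq0.
\]

We claim that $M$ is regular. Let $M_0$ be a preprojective or preinjective summand; it has $\eu{\alpha}{M_0}=0$. Every stable $V$ of dimension $\alpha$ is regular, as $q(\alpha)\leq0$. So one of $\Hom(V,M_0)$ and $\Ext(V,M_0)$ vanishes, and hence both do. Thus $c(\cdot,M_0)$ has no zeros outside codimension $2$. It is constant, so its weight is zero and $M_0=0$. The claim gives $\tau^j(2\beta-\alpha-\tau\alpha)\geq0$ for all $j\in\mathbb{Z}$.

Suppose that $\omega_{\hY}\otimes\hL^2$ also has a nonzero section. The mirror argument gives $\tau^j(2\alpha-\beta-\tau^{-1}\beta)\geq0$ for all $j$. Then each coordinate of the doubly infinite sequence
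\[
\dots,\ \tau^{-1}\alpha,\ \tau^{-1}\beta,\ \alpha,\ \beta,\ \tau\alpha,\ \tau\beta,\ \dots
\]
is concave. It is also nonnegative, because general representations of dimensions $\alpha$ and $\beta$ are regular. So the sequence is constant, and $q(\alpha)=\eu{\alpha}{\beta}=0$. This is false.

Hence $\hP(-1)=\hP(-2)=0$. So $\hP(n)=\binom{n+3}{3}$ and $q(\beta)=-2$. By (\ref{Serre}), $h^0(\omega_{\hY}\otimes\hL^n)=h^0(\hL^{n-4})$ for all $n\geq4$. A nonzero section of $\omega_{\hY}\otimes\hL^4$ therefore trivializes this sheaf, which means that $4\alpha=\beta+\tau^{-1}\beta$. Now $\eu{\tau^{-1}\beta}{\alpha}=\eu{\beta}{\tau\alpha}=-\eu{\alpha}{\beta}=0$. We obtain $\eu{\beta}{\alpha}=4q(\alpha)=-8$, and then
\[
\eu{\beta}{M}=2q(\beta)-\eu{\beta}{\alpha}=4>0.
\]
So each of the infinitely many stable $W$ of dimension $\beta$ maps nontrivially to the semistable representation $M$, and is one of its stable factors. This contradiction completes the proof. \qed

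\section{Proof of Theorem \ref{Finite}}
We first equip the moduli spaces with boundary divisors of bounded denominator.

\begin{Proposition}\label{Complement}
For each $b\geq2$ there is an integer $m\geq2$ with the following property. If $\beta$ is reduced and $\dim\hY=b$, then there is a reduced divisor $\Delta\sim-mK_{\hY}$ such that $(\hY,\Delta/m)$ is klt and $|\Delta|$ defines a generically finite rational map. Moreover, every nontrivial nef line bundle on $\hY$ has at least two independent sections.
\end{Proposition}
\begin{proof}
Put $\kappa=\beta+\tau^{-1}\beta$. By (D), $\beta$ is $\kappa$-stable. Let $X_0$ and $X$ be the moduli spaces for $\kappa$ and for $\kappa+t\alpha$, with $t>0$ small and rational. There is a birational morphism $X\to X_0$. So the weight $\eu{\kappa}{\cdot}$ descends to a nef and big line bundle on $X$.

We claim that no divisor of $R$ that meets the $\alpha$-stable locus is $\kappa$-unstable. Otherwise take a general point $W$ of such a divisor, and let $W_1$, of dimension $\gamma$, be the first step of its Harder-Narasimhan filtration for $\kappa$. The divisor is then $R_\gamma$, so $\eu{\gamma}{\beta-\gamma}=-1$ by (D). As $W$ has only scalar endomorphisms, $\Hom(W/W_1,W_1)=0$ and $\Ext(W/W_1,W_1)\neq0$. Hence
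\[
\eu{\kappa}{\gamma}=\eu{\beta-\gamma}{\gamma}-\eu{\gamma}{\beta-\gamma}\leq-1+1=0,
\]
which contradicts the choice of $W_1$.

A point that is $\kappa$-semistable and $\alpha$-stable is $(\kappa+t\alpha)$-stable. So by Lemma \ref{Codim}, the points stable for both $\alpha$ and $\kappa+t\alpha$ form an open set $U$ that meets every divisor of $R$, except for $R_{\beta_0}$ in the exceptional case. In that case, (C) shows that for either weight a general point of $R_{\beta_0}$ is a nonsplit extension of two nonisomorphic stable representations. These have one-dimensional $\Ext$ in each direction. By Luna's slice theorem, the quotient map near their direct sum is \'etale locally the map $(u,x,y)\mapsto(u,xy)$ on $\C^4\times\C^2$, with $\C^*$ acting on $x,y$ with weights $1,-1$. The induced map from the space of orbits is \'etale away from $x=y=0$. We enlarge $U$ by these points.

In all cases $R\setminus U$ has codimension at least $2$, and the algebraic space $U/G$ maps to both $X$ and $\hY$ by \'etale birational morphisms. Every prime divisor of $X$ or $\hY$ is dominated by a divisor of $R$, which meets $U$. Hence $X$ and $\hY$ are isomorphic in codimension one. Also, by (\ref{Tangent}), $-K_X$ is the nef and big line bundle found above.

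Since $X$ has rational singularities and $K_X$ is Cartier, $X$ has canonical singularities. By \cite{Kol}, $|-mK_X|$ is base point free for some $m\geq2$ depending only on $b$. A general member $\Delta_X$ is reduced, and $(X,\Delta_X/m)$ is klt. Let $\Delta$ be its transform on $\hY$. The two pairs are isomorphic in codimension one and have $\mathbb{Q}$-trivial log canonical divisors, so they have the same discrepancies. This proves the first assertion.

In particular $\hY$ is of Fano type, so a nontrivial nef line bundle on it is semiample with unbounded spaces of sections. As $R\setminus R^{ss}$ has codimension at least $2$, its pullback to $R^{ss}$ is given by a character, and the sections of its powers are semi-invariants on $R$. By (A) and (B), it has at least two sections.
\end{proof}

In (\ref{Product}), at most $\log_2k$ factors differ from $1$, and these have $\alpha_i\circ\beta\leq k$ and $c_i<k$. So it suffices to prove Theorem \ref{Finite} for stable $\alpha$. We prove the mirror statement, that only finitely many $\hP$ have $\hP(1)=k$ and $\beta$ stable. By Proposition \ref{Reduce} we may assume that $\beta$ is reduced. By Theorem \ref{Degree} we may fix $b=\dim\hY$. The case $b\leq1$ is trivial.

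Hacon and Xu \cite[Theorem 1.3]{HX} prove that the projective klt pairs $(X,B)$ of fixed dimension form a bounded family if $B$ is big, $K_X+B\sim_{\mathbb{Q}}0$, and the coefficients of $B$ lie in a fixed finite set of rational numbers. So the pairs $(\hY,\Delta)$ of Proposition \ref{Complement} are fibers of a projective family $(\YY,\mathcal{D})\to T$ of finite type. Call these fibers \emph{marked}. By Noetherian induction we may assume that $T$ is irreducible and that the marked points are dense. We may also shrink $T$ and replace it by finite covers. The spreading out that follows is as in \cite[Section 2]{HX}.

\smallskip
\noindent\emph{Step 1: the geometric generic fiber $\YY_{\bar\eta}$ is of Fano type.}
Shrink $T$ so that it is smooth, the family is flat with normal fibers, and there is a fiberwise log resolution. Arrange also that the sheaves $\OO(mK_{\YY/T}+\mathcal{D})$ and $\OO(\mathcal{D})$ are flat and commute with base change, as do their direct images. The first sheaf is trivial on the marked fibers. So after shrinking it is invertible, and it is trivial on all fibers. The log resolution shows that $(\YY_{\bar\eta},\mathcal{D}_{\bar\eta}/m)$ is klt. The sections of $\OO(\mathcal{D})$ give a generically finite map on a marked fiber, hence on the generic one. So $\mathcal{D}_{\bar\eta}$ is big, as required.

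It follows that $\Pic\YY_{\bar\eta}$ is free of finite rank. Its nef cone is cut out by finitely many curves, and its monoid of nef classes is generated by finitely many nontrivial semiample bundles $N_1,\dots,N_s$. After a finite cover and shrinking, generators of $\Pic\YY_{\bar\eta}$ extend to $\YY$, the curves extend to flat families, and each $N_i$ is semiample and nontrivial on every fiber.

\smallskip
\noindent\emph{Step 2: every nef line bundle on a fiber is a sum of the $N_i$.}
After shrinking, all fibers have $H^1(\OO)=H^2(\OO)=0$, and the family is topologically locally trivial. So the groups $\Pic\YY_t=H^2(\YY_t,\mathbb{Z})$ form a local system. For very general $t$, this group is the specialization of $\Pic\YY_{\bar\eta}$, so it is generated by line bundles on $\YY$. By local constancy the same holds for all $t$. A class that is nef on $\YY_t$ is nonnegative on the chosen families of curves. It is therefore nef on $\YY_{\bar\eta}$, and so is a sum of the $N_i$.

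\smallskip
\noindent\emph{Step 3.}
On a marked fiber, write $\hL=\sum n_iN_i$ with $n_i\geq0$. Each $N_i$ has at least two sections there, by Proposition \ref{Complement}. So (\ref{Hopf}) gives $\sum n_i\leq k-1$. This leaves finitely many choices for the $n_i$. For each choice, $\hP(n)=\chi(\YY_t,n\sum n_iN_i)$ does not depend on $t$. \qed

\section{Connection to Littlewood-Richardson Coefficients}\label{LR}
Every nonzero function $n\mapsto c^{n\nu}_{n\lambda,n\mu}$ is the stretching polynomial of a triple flag quiver \cite{DW00}. Our upper bounds therefore apply to it. We now construct the examples needed to finish Theorem \ref{Degree}.

Let $Q$ have $s$ outer vertices, each with one arrow to a central vertex. Take $\beta=(2;1,\dots,1)$ and $\alpha=(r;a_1,\dots,a_s)$ with $\sum a_i=2r$ and $a_i\leq r$. Then $P(n)$ is the dimension of the $\SL_r$ invariants in $\bigotimes_iV_{(n^{a_i})}$. This is the coefficient of the Schur function $s_{((2n)^r)}$ in $\prod_is_{(n^{a_i})}$. The product is the skew Schur function of rectangles placed corner to corner, a shape that stretches with $n$. So $P$ is a stretched Littlewood-Richardson coefficient.

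For $s=4$ we have $\beta\circ n\beta=n+1$ and $q(\beta)=0$. By (\ref{Product}), $\alpha=(k-1)\beta$ gives $P(n)=\binom{n+k-1}{k-1}$, of degree $k-1$.

For $s=5$, the moduli space of five points of equal weight on $\mathbb{P}^1$ is $\dP$, and the nonstable locus in $R$ has codimension $2$. A nef and big divisor $H$ on $\dP$ is effective. So by (A) it has weight $\eu{\alpha}{\cdot}$ for a dimension vector $\alpha$, and $\alpha\circ\beta=h^0(H)$. The stable decomposition of $\alpha$ gives $H=\sum c_iH_i$ with each $H_i$ effective and nonzero. By (C) and (\ref{Intersection}), $H_i\cdot H_j=0$ for $i\neq j$. Then $c_iH_i^2=H\cdot H_i\geq0$ for all $i$, and some $H_i^2$ is positive. The Hodge index theorem leaves a single $H_i$, and $c_i=1$ because $q(\alpha_i)=-H_i^2<0$. So $\alpha$ is stable, and
\[
\deg P=1-q(\alpha)=H^2+1.
\]
This completes the proof of Theorem \ref{Degree}. For instance, $H=-K_\dP$ gives $\alpha=(5;2,2,2,2,2)$. Here $Y$ is the six-dimensional moduli space of five lines in $\mathbb{P}^4$, and $P(1)=6$. Kronecker quiver examples of a similar kind were used in \cite{CDW} to disprove log-concavity.

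\begin{Corollary}
For each $k\geq1$, the Littlewood-Richardson coefficients of value $k$ stretch to finitely many polynomials, whose largest degree is $D(k)$. If $c^\nu_{\lambda,\mu}=3$, then $c^{n\nu}_{n\lambda,n\mu}$ is $2n+1$ or $\binom{n+2}{2}$. If $c^\nu_{\lambda,\mu}=4$, then it is $3n+1$, $(n+1)^2$, or $\binom{n+3}{3}$.
\end{Corollary}

\end{document}
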